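\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Lap}{\Delta}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\title[Collinear and conjugate cone points]{Resolvent estimates on conic manifolds with collinear and conjugate cone points}
\author{Claude}
\date{Autonomous unpublished manuscript}

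\begin{document}

\begin{abstract}
Baskin and Wunsch proved a lossless resolvent estimate on geometrically non-trapping conic manifolds in which no three cone points are collinear and no two are conjugate. We replace these two conditions by the requirement that almost every geodesic issuing from a cone point miss the cone points, and we bound the resonance-free region in terms of the measure of the near misses. An example shows that geometric non-trapping alone is not enough, even on the real axis.

For flat surfaces we characterize both the estimate on the real axis and the existence of a logarithmic resonance-free region. In particular, the lossless estimate holds outside a polygon if and only if the billiard flow is non-trapping.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a manifold of dimension $n\ge2$ with conic singularities and finitely many Euclidean ends. Write $\Lap\ge0$ for the Friedrichs Laplacian and $R(\lambda)=(\Lap-\lambda^2)^{-1}$. Fix $\chi\in C_c^\infty(X)$ equal to $1$ near a compact set whose complement is a union of exteriors of Euclidean balls. We say that the \emph{non-trapping estimate} holds in a region if there are $C,T$ such that, in the part of the region where $\Re\lambda>C$, the continuation of $\chi R(\lambda)\chi$ from $\Im\lambda>0$ has no poles and satisfies
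\begin{equation}\label{NT}
\norm{\chi R(\lambda)\chi}_{L^2\to L^2}\le C|\lambda|^{-1}e^{T|\Im\lambda|}.
\end{equation}
Baskin and Wunsch \cite{BW} proved it in a region $\Im\lambda>-\delta\log\Re\lambda$ under three hypotheses, whose terms are recalled in Section~\ref{sec:geometry}:
\begin{enumerate}
\item[(H1)] Geometric geodesics leave each compact set in uniformly bounded time.
\item[(H2)] No geometric geodesic meets three cone points.
\item[(H3)] There are no conjugate pairs of cone points.
\end{enumerate}

Let $Y$ be the union of the links of the cone points. Each $y\in Y$ is the initial direction of a geodesic $\gamma_y$. Let $\Gamma\subset Y$ be the set of $y$ for which $\gamma_y$ ends at a cone point, and let $m(\ep)$ be the measure of the set of $y$ for which $\gamma_y$ comes back to within distance $\ep$ of a cone point. Under (H1), $m(\ep)$ decreases to the measure $|\Gamma|$ as $\ep\to0$. Our main theorem uses neither (H2) nor (H3).

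\begin{theorem}\label{thm:main}
Assume \textup{(H1)} and $|\Gamma|=0$. Then there is $\delta>0$ such that the non-trapping estimate holds for
$$
\Im\lambda>\delta\log\Big(m\big((\Re\lambda)^{-\delta}\big)+(\Re\lambda)^{-1}\Big).
$$
\end{theorem}

\begin{corollary}\label{cor:main}
Assume \textup{(H1)}. If $|\Gamma|=0$, and in particular if \textup{(H3)} holds, then the non-trapping estimate holds in every half-plane $\Im\lambda>-A$. If $m(\ep)=O(\ep^\sigma)$ for some $\sigma>0$, it holds in a region $\Im\lambda>-\delta\log\Re\lambda$.
\end{corollary}

Hypotheses (H2) and (H3) together give $\sigma=n-1$ (Lemma~\ref{lem:BW}), so the corollary contains the theorem of \cite{BW}. The applications made there to local smoothing \cite{Bu04} and resonance expansions \cite{TZ} are deduced from \eqref{NT}, and extend accordingly.

On flat surfaces we can also weaken (H1), to the following condition on ordinary geodesics:
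\begin{enumerate}
\item[(H0)] Geodesic segments that miss the cone points and lie in a given compact set have bounded length.
\end{enumerate}
Let $D$ be the supremum of the lengths of geometric geodesics that begin and end at cone points.

\begin{theorem}\label{thm:flat}
Let $X$ be an orientable flat surface with cone points and Euclidean ends, with $\Gamma\ne\emptyset$.
\begin{enumerate}
\item[(a)] The non-trapping estimate holds on the real axis if and only if \textup{(H0)} holds. It then holds in a half-plane $\Im\lambda>-\delta$.
\item[(b)] If \textup{(H0)} holds and no geometric geodesic is closed, then for every $\delta>0$ the estimate holds for
$$
\Im\lambda>-\Big(\frac1{2D}-\delta\Big)\log\Re\lambda.
$$
\item[(c)] If \textup{(H0)} holds and some geometric geodesic is closed, then there are resonances $\lambda_j$ with $\Re\lambda_j\to\infty$ and $\Im\lambda_j\to-\Lambda$ for some $\Lambda\in(0,\infty)$.
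\end{enumerate}
\end{theorem}

The hypothesis of (b) is equivalent to (H1). The theorem applies to polygons by doubling.

\begin{corollary}\label{cor:polygon}
Let $\Omega\subset\RR^2$ be a finite union of disjoint closed polygons with connected complement, and impose Dirichlet or Neumann conditions. The non-trapping estimate holds on the real axis if and only if the billiard trajectories that miss the vertices leave each compact set in uniformly bounded time. It then holds for $\Im\lambda>-\delta$. Part \textup{(b)} of Theorem~\ref{thm:flat} holds for both boundary conditions, and part \textup{(c)} for the Neumann condition, geometric geodesics being taken on the double of $\RR^2\setminus\Omega$.
\end{corollary}

The estimate for non-trapping polygons was conjectured by Chandler-Wilde, Graham, Langdon and Spence \cite{CGLS}. It was proved in \cite{BW} when no three vertices are collinear and the double satisfies (H1). Corollary~\ref{cor:polygon} removes both restrictions. Part (c) also addresses Remark~1 of \cite{BW}, which asks about propagation along geometric geodesics that are not global limits of ordinary ones: such propagation cannot be ruled out.

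Under (H1)--(H3), Galkowski \cite{Ga} showed that any $\delta<(n-1)/2D$ is admissible in the theorem of \cite{BW}. Hillairet and Wunsch \cite{HW} described the resonances at the edge of this region, which is generically optimal (see also \cite{Ga}). Part (b) obtains the same constant on flat surfaces with arbitrarily many collinear cone points. For the propagator and trace formula along geodesics with several geometric diffractions, see Ford, Hassell and Hillairet \cite{FHH} and Bogomolny, Pavloff and Schmit \cite{BPS}. We do not compute the best $\delta$ in Theorem~\ref{thm:main}, and we obtain (c) for the Dirichlet problem only under an extra condition (Section~\ref{sec:polygons}).

One might hope that (H1) alone implies \eqref{NT}, at least for real $\lambda$. This is false: diffraction by itself can trap waves, at the cost of a full power of $\lambda$. So the hypothesis on $\Gamma$ cannot be dropped from Theorem~\ref{thm:main}.

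\begin{theorem}\label{thm:example}
There is a conic surface with one Euclidean end that satisfies \textup{(H1)}, and a sequence of real $\lambda_j\to\infty$, such that $\norm{\chi R(\lambda_j)\chi}\ge c>0$.
\end{theorem}

To prove Theorem~\ref{thm:main} we show that an outgoing solution is controlled by its restriction to a wavelength-sized neighborhood of the cone points. Only low angular modes reach that neighborhood, and they cannot concentrate on a small set of directions. Our phase space and commutants are adapted from Melrose--Wunsch \cite{MW} and Hintz \cite{Hi}, and the separate treatment of low modes is close in spirit to Duyckaerts' work on inverse square potentials \cite{Du}. For Theorem~\ref{thm:flat} we use the conic scattering matrix of Cheeger--Taylor \cite{CT} and a contradiction argument in the manner of Burq \cite{Bu02} to reach a matrix Wiener--Hopf problem. Wiener--Hopf methods and Gaussian integrals have a long history in multiple diffraction by edges; see \cite{We,Bo}.

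\section{Geometric set-up}\label{sec:geometry}

\subsection{The geodesic flow}
We regard $X$ as a manifold with compact boundary $Y$, whose components are the cone points. By \cite[Theorem 1.2]{MW}, near $Y$ the metric can be written as
$$
g=dr^2+r^2k(r),
$$
with $k(r)$ a smooth family of metrics on $Y$. We give $Y$ the metric $k(0)$. After scaling $g$, we may assume that this form is valid on a collar $\{r\le4\}$ on which $\chi=1$ and $|\pa_rk|\le k/10$. We extend $r$ smoothly, with $r\ge4$ off the collar and $r$ constant near infinity.

The geodesics that meet $Y$ are radial in the collar. A \emph{geometric geodesic} is a concatenation of geodesics in which each arrival point and the following departure point are joined by a geodesic of length $\pi$ in $Y$. Limits of geodesics of $X^\circ$ are geometric \cite[\S2.1]{BW}.

In the collar, write covectors as $\xi\,dr+r\mu\cdot dy$. The unit cosphere bundle $\Sigma^\circ$ of $X^\circ$ then extends to a manifold with boundary $\Sigma$, given there by $\xi^2+|\mu|^2=1$. Let $H$ generate the geodesic flow $\varphi_s$. Hamilton's equations show that $V=rH$ is smooth on $\Sigma$ and tangent to $\pa\Sigma$, and that in the collar
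\begin{equation}\label{convex}
Hr=\xi,\qquad H(r\xi)\ge\tfrac12,\qquad |H(r^2|\mu|^2)|\le Cr^2|\mu|^2.
\end{equation}
On $\pa\Sigma$ put $\xi=-\cos s$, $|\mu|=\sin s$. Then $Vs=\sin s$, while $(y,\mu/|\mu|)$ follows the geodesic flow of $Y$ with speed $\sin s$. Hence the endpoints
$$
\Upsilon^-=\exp_y(-s\mu/|\mu|),\qquad \Upsilon^+=\exp_y((\pi-s)\mu/|\mu|)
$$
are constant along $V$. They are smooth for $\xi<1$ and $\xi>-1$ respectively, and are joined by a geodesic of length $\pi$.

\begin{lemma}\label{lem:flow}
Fix $T$, $N$ and a compact subset of $X$. If a geodesic segment of length $|s|\le T$ starting at $q$ lies in this set and in $\{r\ge\ep\}$, $\ep\le\frac12$, then the derivatives of $\varphi_s$ at $q$ of order at most $N$ are $O(\ep^{-C})$.
\end{lemma}

\begin{proof}
By \eqref{convex}, $(r^2)''\ge1$ in the collar. Each of the boundedly many passages through the collar therefore contributes $O(\log(1/\ep))$ to $\tau=\int ds/r$, which is the time parameter of $V$. By Gronwall's inequality the derivatives of $\exp(\tau V)$ are $O(e^{C|\tau|})$. Since $r\ge\ep$, the change of parameter from $\tau$ to $s$ costs only further powers of $\ep$.
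\end{proof}

\subsection{Returning geodesics}
For $\ep<1$ let $Y_\ep$ be the set of $y$ for which $\gamma_y$ meets $\{r<\ep\}$ after having left the collar, so that $m(\ep)=|Y_\ep|$. Under (H1) the geodesics $\gamma_y$, $y\notin\Gamma$, escape. Hence $\bigcap_\ep Y_\ep=\Gamma$.

Let $y_0\in\Gamma$ and let $L$ be the length of $\gamma_{y_0}$. For $y$ near $y_0$, let $\eta(y)$ be the value of $r\mu$ when $\gamma_y$ crosses $r=1$ at a time near $L-1$. Hypothesis (H3), the transversality of the flowouts of the cone points, says that $d\eta(y_0)$ is always invertible.

\begin{lemma}\label{lem:BW}
Assume \textup{(H1)} and \textup{(H3)}. Then $\Gamma$ is countable. If \textup{(H2)} also holds, then $m(\ep)=O(\ep^{n-1})$.
\end{lemma}

\begin{proof}
By \eqref{convex}, $\gamma_y$ passes the endpoint of $\gamma_{y_0}$ at a distance comparable to $|\eta(y)|$, hence to $d(y,y_0)$. So the pairs $(y_0,L)$ form a discrete set, and $\Gamma$ is countable.

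Now assume (H2), and let $y_j\in Y_{\ep_j}$ with $\ep_j\to0$ and $y_j\to y_0$. A subsequence of the $\gamma_{y_j}$ converges to a geometric geodesic that meets a second cone point and no third. Thus $y_0\in\Gamma$ and $d(y_j,y_0)\le C\ep_j$. By compactness, $\Gamma$ is finite and $Y_\ep$ lies within distance $C\ep$ of it.
\end{proof}

Corollary~\ref{cor:main} follows from this lemma and Theorem~\ref{thm:main}.

\section{Estimates for outgoing solutions}

\subsection{Preliminaries}
For $\Im\lambda\ge1$, the spectral theorem gives \eqref{NT}. We therefore assume that
$$
h=(\Re\lambda)^{-1}\ \text{is small},\qquad -C_0\log(1/h)\le\Im\lambda\le1,
$$
and put $\kappa=1+|\Im\lambda|$. We write $A\lesssim B$ for $A\le Ce^{C\kappa}B$. It is enough to prove \eqref{NT} away from the poles, since a bounded meromorphic function has none.

Let $K$ be a compact set that contains $\supp\chi$ in its interior and whose complement is a union of exteriors of balls. For $f\in L^2$ supported in $\supp\chi$, set
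$$
u=h^{-1}R(\lambda)f,\qquad \cN=\norm{u}_{L^2(K)}+\norm f .
$$
The estimate \eqref{NT} follows from $\cN\lesssim\norm f$.

Let $\cI\subset\Sigma$ be the open set of \emph{incoming} points, those whose backward geodesic never meets $K$. Take $\chi_0$ supported in $K$ and equal to $1$ near $\supp\chi$. In each end, $(1-\chi_0)u=-R_0(\lambda)[\Lap,\chi_0]u$, where $R_0$ is the free outgoing resolvent. Its cut-off norm is $\lesssim h$, and off the diagonal its kernel is $e^{i\lambda|z-z'|}$ times a symbol (see \cite[Chapter 3]{DZ}). Elliptic regularity and non-stationary phase give
\begin{equation}\label{outgoing}
\norm u_{L^2(K')}+\norm{h\nabla u}_{L^2(K')}\lesssim\cN,\qquad \norm{Bu}=O(h^\infty)\cN .
\end{equation}
Here $K'$ is any fixed compact set, and $B$ is any semiclassical pseudodifferential operator compactly microsupported near a point of $\cI$.

\subsection{Non-concentration at the cone points}
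The next bound is of the type proved by Perthame and Vega \cite{PV}.

\begin{lemma}\label{lem:morawetz}
For $h\le\sigma\le2$,
$$
\int_{r\le\sigma}\big(|u|^2+|h\nabla u|^2\big)\lesssim\sigma\cN^2,\qquad \int_{r\le2}r^{-1}|u|^2\lesssim\log(1/h)\,\cN^2.
$$
\end{lemma}

\begin{proof}
Let $\Theta$ be the supremum of $\sigma^{-1}\int_{r\le\sigma}(|u|^2+|h\nabla u|^2)$ over $C_1h\le\sigma\le2$, with $C_1$ to be chosen. By \eqref{outgoing} we need only consider $\sigma\le\frac13$. Let $b$ be nondecreasing, with $b(t)=t$ for $t\le2$ and $b$ constant for $t\ge3$. Let $\psi$ be a cutoff equal to $1$ on $[0,1]$ and supported in $[0,2]$. Put
$$
Z=b(r/\sigma)\psi(r)\pa_r,\qquad w=\operatorname{div}Z,\qquad F=h^2(\Lap-\Re\lambda^2)u.
$$
Then $|F|\le h|f|+Ch\kappa|u|$, and integration by parts gives
$$
2h^2\!\int\nabla Z(\nabla u,\nabla\bar u)=\Re\!\int F\,\overline{(2Zu+wu)}-h^2\Re\!\int\bar u\,\nabla w\cdot\nabla u .
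$$
There is no contribution from $r=0$, because $u$ has finite energy and $Z=O(r)$.

We have $\nabla Z\ge0$ for $r\le1$ and $\nabla Z\ge g/2\sigma$ for $r\le2\sigma$. Also $|w|\le C/\sigma$ and $|\nabla w|\le C\max(r,\sigma)^{-2}$. Summing over dyadic shells,
$$
\sigma^{-1}\int_{r\le2\sigma}|h\nabla u|^2\le C(h/\sigma)\Theta+Ce^{C\kappa}\cN^2 .
$$
Pairing the equation with $\psi(r/\sigma)u$ gives the same bound for $\sigma^{-1}\int_{r\le\sigma}|u|^2$. For $C_1$ large we may absorb $\Theta$, and the first claim follows.

For the second, sum the first over dyadic shells in $r\ge h$. On $r\le h$, apply the Hardy inequality $\int r^{-1}|v|^2\le C\norm v\norm v_{H^1}$ to $v=\psi(r/h)u$.
\end{proof}

\subsection{A phase space functional}
The metric $r^{-2}g$ has bounded geometry. Choose a uniformly locally finite partition of unity $\sum\psi_i^2=1$ on $X^\circ$, subordinate to uniform charts $U_i$ for this metric. On $U_i$ the function $r$ is comparable to a constant $\sigma_i$, and $h^2\Lap$ is a semiclassical differential operator with parameter $h_i=h/\sigma_i$ and uniformly smooth coefficients.

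Given a real $a\in C_c^\infty(\Sigma^\circ)$, extend it homogeneously of degree $0$ and multiply by a fixed cutoff to $|\zeta|_g\approx1$. Call the result $\tilde a$, and put
$$
\Op(a)=\sum_i\psi_i\Op^w_{h_i}(\tilde a)\psi_i,\qquad W(a)=\langle\Op(a)u,u\rangle .
$$
Let $\norm a_N$ be the $C^N$ norm with respect to vector fields tangent to $\pa\Sigma$, where $N$ is large and fixed.

\begin{lemma}\label{lem:W}
Let $h\le\rho\le1$, and let $a$ be supported in $\{r\ge\rho/2\}$ over a fixed compact set. Put $\mathsf e=(h/\rho)^{1/2}\norm a_N\cN^2$. Then:
\begin{enumerate}
\item[(i)] $|W(Ha)-2\Im\lambda\,W(a)|\lesssim\sup|a|\,\norm f\cN+\mathsf e$;
\item[(ii)] if $a\ge0$, then $-W(a/r)\lesssim\mathsf e$;
\item[(iii)] if $a$ is a function on $X$, then $|W(a/r)-\int r^{-1}a|u|^2|\lesssim\mathsf e$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the semiclassical calculus \cite[Chapter 4]{Zw} in each chart, where remainders are controlled by finitely many derivatives of the symbol. A remainder of size $h_i/\sigma_i$ in each chart contributes
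$$
C\norm a_N\sum_{\sigma_i\ge\rho/C}h\sigma_i^{-2}\norm u_{L^2(U_i)}^2\lesssim(h/\rho)\norm a_N\cN^2,
$$
by Lemma~\ref{lem:morawetz}. So (ii) is the sharp G\aa rding inequality. Since $(h^2\Lap-1)u=hf+O(h\kappa)u$, a symbol of size $\sigma_i^{-1}$ that is divisible by $|\zeta|_g^2-1$ contributes an error of the same size. This gives (iii).

Up to errors of these two kinds, $\frac ih[h^2\Lap,\Op(a)]=2\Op(Ha)$. On the other hand, the equation gives
$$
\big\langle\tfrac ih[h^2\Lap,\Op(a)]u,u\big\rangle=4\Im\lambda\,W(a)+O\big(\norm f\norm{\Op(a)u}\big).
$$
Finally $\norm{\Op(a)}\le C\sup|a|+C(h/\rho)^{1/2}\norm a_N$, and (i) follows.
\end{proof}

\section{The resolvent estimate}

In this section we assume (H1) and prove Theorem~\ref{thm:main}. Let $M\ge2$ satisfy $M^{2n+6}\le h^{-1/4}$, and put $\rho=Mh$.

\subsection{Propagation along geometric geodesics}

\begin{proposition}\label{prop:control}
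We have $\norm u_{L^2(K)}^2\lesssim\cE$, where
$$
\cE=\norm f\cN+M^{-1/2}\cN^2+\rho^{-1}\int_{r\le4\rho}|u|^2.
$$
\end{proposition}

\begin{proof}
Call $q\in\Sigma^\circ$ \emph{controlled} if $W(b)\lesssim\cE$ for some fixed $b\in C_c^\infty(\Sigma^\circ)$ with $b\ge0$ and $b(q)>0$. The controlled set is open, and contains $\cI$ by \eqref{outgoing}. By Lemma~\ref{lem:W}(ii), $W(e)\lesssim\norm e_N\cE$ whenever $e$ is supported in a fixed compact set of controlled points. Applying Lemma~\ref{lem:W}(i) to $b\circ\varphi_{-s}$ and integrating in $s$ shows that the controlled set is forward invariant under the flow in $\Sigma^\circ$.

Let $\chi_\rho$ be a fixed function of $r/\rho$ that vanishes for $r\le\rho$ and equals $1$ for $r\ge2\rho$. Suppose that $a\ge0$ is smooth up to $\pa\Sigma$, that $e$ is as above, and that $\norm a_{N+1}+\norm e_N\lesssim1$. We claim that
\begin{equation}\label{principle}
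Ha\le-3\kappa a+e\quad\Longrightarrow\quad W(\chi_\rho a)\lesssim\cE .
\end{equation}
Indeed, $|W(aH\chi_\rho)|\lesssim\cE$ by Lemma~\ref{lem:W}(ii) and (iii). So Lemma~\ref{lem:W}(i) gives $|W(\chi_\rho(Ha-2\Im\lambda\,a))|\lesssim\cE$. Now apply Lemma~\ref{lem:W}(ii) to $r\chi_\rho(e-Ha+2\Im\lambda\,a-a)\ge0$.

Next fix $y_0\in Y$. Suppose that the incoming radial point $(r,y,\xi,\mu)=(1,y,-1,0)$ is controlled whenever $y$ is joined to $y_0$ by a geodesic of length $\pi$. We show that $\gamma_{y_0}$ is then controlled. By openness and forward invariance, we can choose $\phi^\pm\in C^\infty(Y;[0,1])$ such that:
\begin{itemize}
\item $\phi^+(y_0)=1$;
\item $\phi^-=1$ at all points joined to $\supp\phi^+$ by a geodesic of length $\pi$;
\item the incoming radial points with $0<r\le1$ and $y\in\supp\phi^-$ are controlled.
\end{itemize}
Let $\beta(\xi)$ be nonincreasing, equal to $1$ near $-1$ and to $0$ near $1$. On $\pa\Sigma$ define
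$$
G_0=1-\beta(\xi)\phi^-(\Upsilon^-)-(1-\beta(\xi))\phi^+(\Upsilon^+).
$$
Then $0\le G_0\le1$ and
$$
VG_0=\beta'(\xi)|\mu|^2\big(\phi^+(\Upsilon^+)-\phi^-(\Upsilon^-)\big)\ge0.
$$
Extend $G_0$ smoothly to the collar. Then $VG_0\ge-Cr$, that is, $HG_0\ge-C$. Put
$$
G=G_0+C_1r\xi+Ar^2|\mu|^2 .
$$
We choose $C_1$ large, then $\delta$ small, then $A$ large. Take $\delta$ so small that $G_0+C_1r\xi$ differs from the boundary value of $G_0$ by less than $\frac15$ when $r\le\delta$. On $\{r\le\delta,\ G\le\frac12\}$ we then have $Ar^2|\mu|^2\le1$. By \eqref{convex}, $HG\ge1$ on this set, for a $C_1$ that does not depend on $\delta$ or $A$.

Let $\theta$ and $\psi$ be nonincreasing cutoffs. We take $\theta=1$ on $(-\infty,\frac14]$ and $\theta=0$ on $[\frac12,\infty)$, and $\psi=1$ on $[0,\delta/2]$ and $\psi=0$ on $[\delta,\infty)$. Then $a=e^{-3\kappa G}\theta(G)\psi(r)$ satisfies
$$
Ha\le-3\kappa a+e^{-3\kappa G}\theta(G)\psi'(r)\xi .
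$$
On the support of the last term $|\mu|\le2\delta^{-1}A^{-1/2}$. For large $A$ it therefore splits into a nonpositive part near $\xi=1$ and a smooth part $e$ near $\xi=-1$. As $A\to\infty$, the support of $e$ approaches the incoming radial points with $\delta/2\le r\le\delta$ and $y\in\supp\phi^-$. So it is controlled for large $A$, and \eqref{principle} applies. Since $G<\frac14$ at the points $(r,y_0,1,0)$ with $r\le\delta/2$, these points are controlled, and hence so is $\gamma_{y_0}$.

It follows that from an uncontrolled point we could travel backwards indefinitely along a geometric geodesic without entering $\cI$. This contradicts (H1), so every point of $\Sigma^\circ$ is controlled.

Finally, let $\psi$ be a nonincreasing cutoff from $r=1$ to $r=2$. Apply \eqref{principle} to $a=e^{-6\kappa r\xi}\psi(r)$ and $e=-e^{-6\kappa r\xi}\psi'(r)$. Together with Lemma~\ref{lem:W}(ii) and (iii), this bounds $\int_{K\cap\{r\ge2\rho\}}|u|^2$. The integral over $r\le2\rho$ is at most $\cE$.
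\end{proof}

\subsection{Low angular modes}
In the collar write the volume form as $r^{n-1}J\,dr\,dy$, with $J=1$ at $r=0$, and put $w=J^{1/2}u$. Fix $\psi\in C_c^\infty((1,2))$ with $\int\psi=1$. Let $\phi$ run over a real orthonormal basis of eigenfunctions of $\Lap_Y$, with eigenvalues $\ell_\phi$. Define the \emph{incoming amplitudes}
$$
\alpha_\phi=\int\psi(r)e^{i\lambda r}r^{(n-1)/2}\langle w(r),\phi\rangle_{L^2(Y)}\,dr .
$$

\begin{proposition}\label{prop:modes}
With $\mathcal F=\norm f\cN+h^{1/2}\cN^2$,
$$
\rho^{-1}\int_{r\le4\rho}|u|^2\lesssim M^{-1}\cN^2+M^C\Big(\mathcal F+\max_{\ell_\phi\le M^4}|\alpha_\phi|^2\Big).
$$
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:morawetz}, the modes of $w$ with $\ell_\phi>M^4$ contribute at most
$$
C\rho^{-1}M^{-4}\int_{r\le4\rho}r^2(|\nabla u|^2+|u|^2)\lesssim M^{-2}\cN^2.
$$
There are $O(M^{2n-2})$ other modes. Fix one, and put $\ell=\ell_\phi$, $c=\langle w,\phi\rangle$, $v=r^{(n-1)/2}c$ and $\sigma=hM^{2n+6}\le h^{3/4}$.

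Conjugation by $J^{1/2}$ turns $\Lap$ into $-\pa_r^2-\frac{n-1}r\pa_r+r^{-2}Q(r)$. Here $Q(r)$ is a smooth family of second order operators on $Y$ with $Q(0)=\Lap_Y$. Hence
\begin{equation}\label{ode}
-c''-\tfrac{n-1}rc'+(\ell r^{-2}-\lambda^2)c=F,
\end{equation}
where $|F|\le CM^4r^{-1}\norm{w(r)}+Ch^{-1}\norm{f(r)}$, with norms in $L^2(Y)$. We use this equation in three ways.

First, $A(r)=\frac12e^{i\lambda r}(v+iv'/\lambda)$ satisfies $A'=\frac i{2\lambda}e^{i\lambda r}(v''+\lambda^2v)$, and $|\int\psi A-\alpha_\phi|\lesssim h\cN$. Integrating $A'$ from $\sigma$ and using Lemma~\ref{lem:morawetz} on dyadic shells,
$$
|A(\sigma)|\lesssim|\alpha_\phi|+M^4(h/\sigma)\cN+\norm f .
$$

Second, multiply \eqref{ode} by $r^{n-1}\bar c$, integrate over $(0,\sigma)$ and take imaginary parts. Lemma~\ref{lem:morawetz} gives
$$
h|\Im(\bar vv')(\sigma)|\lesssim\norm f\cN+\big(hM^4\log(1/h)+\sigma\big)\cN^2\lesssim\mathcal F .
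$$
The boundary term at $0$ vanishes along a sequence, because $c$ has finite energy. For $n\ge3$ this follows from Hardy's inequality, and for $n=2$ from $|c|^2=O(\log(1/r))$. Now $|v+iv'/\lambda|^2=|v|^2+|v'/\lambda|^2-2\Im(\bar vv'/\lambda)$ and $1/\lambda=h+O(h^2\kappa)$. Therefore
$$
|v(\sigma)|^2+|hv'(\sigma)|^2\lesssim|A(\sigma)|^2+\mathcal F.
$$

Third, put
$$
P=r^n\big(|c'|^2+(\Re\lambda^2-\ell r^{-2})|c|^2\big)+(n-2)r^{n-1}\Re(\bar cc').
$$
This also tends to $0$ along a sequence $r\to0$. With $\tilde F=F+i\Im(\lambda^2)c$, equation \eqref{ode} gives the Pohozaev identity
$$
P'=2\Re(\lambda^2)\,r^{n-1}|c|^2-r^{n-1}\Re\big(\tilde F\,\overline{(2rc'+(n-2)c)}\big).
$$
Multiply by $h^2$ and integrate over $(0,\sigma)$. By Lemma~\ref{lem:morawetz} the last term contributes $\lesssim\sigma\mathcal F$. Also $h^2P(\sigma)\le C\sigma(|v(\sigma)|^2+|hv'(\sigma)|^2)$.

Combining the three estimates,
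$$
\rho^{-1}\int_0^\sigma|c|^2r^{n-1}dr\lesssim\frac\sigma\rho\big(|\alpha_\phi|^2+\mathcal F\big)+M^{1-2n}\cN^2 .
$$
Since $\sigma\ge4\rho$, summing over the modes completes the proof.
\end{proof}

\begin{proposition}\label{prop:amplitude}
If $h\le\ep\le\frac12$ and $\ell_\phi\le M^4$, then
$$
|\alpha_\phi|^2\lesssim M^C\Big(\norm f\cN+\big(m(\ep)+h^{1/2}\ep^{-C}\big)\cN^2\Big).
$$
\end{proposition}

\begin{proof}
We have $\alpha_\phi=\langle u,\Phi\rangle$, where $\Phi=\psi(r)e^{-i\bar\lambda r}r^{-(n-1)/2}J^{-1/2}\phi$ is a WKB state on the incoming radial rays. By Sobolev embedding $\norm\phi_{C^N}\le CM^C$.

Let $\mathcal G$ be the set of incoming radial points with $1\le r\le2$ and $y\notin Y_\ep$. Their backward geodesics stay in $\{r\ge\ep\}$. By (H1) they lie in a fixed compact subset of $\cI$ after a fixed time $T$. By Lemma~\ref{lem:flow}, the same holds on an $\ep^{C}$-neighborhood of $\mathcal G$, with $\ep/2$ in place of $\ep$. Choose $0\le b\le1$ supported in this neighborhood, with $b=1$ on $\mathcal G$ and $\norm b_N\le\ep^{-C}$.

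Lemma~\ref{lem:flow} gives $\norm{b^2\circ\varphi_s}_N\le\ep^{-C}$ for $0\le s\le T$. Apply Lemma~\ref{lem:W}(i) to these symbols and integrate in $s$. Bounding $W(b^2\circ\varphi_T)$ by \eqref{outgoing} and Lemma~\ref{lem:W}(ii), we get
$$
W(b^2)\lesssim\norm f\cN+h^{1/2}\ep^{-C}\cN^2 .
$$
By the sharp G\aa rding inequality, $\norm{\Op(b)u}^2$ obeys the same bound.

By stationary phase, $\Op(b)\Phi=b(r,y,-1,0)\Phi$ up to an error of norm $\lesssim h\ep^{-C}M^C$. Since $b=1$ on $\mathcal G$,
$$
\norm{\Phi-\Op(b)\Phi}\lesssim M^C\big(m(\ep)^{1/2}+h\ep^{-C}\big).
$$
Now write $\alpha_\phi=\langle\Op(b)u,\Phi\rangle+\langle u,\Phi-\Op(b)\Phi\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\ep=h^{\delta_0}$, with $\delta_0$ so small that $h^{1/2}\ep^{-C}\le h^{1/4}$. The three propositions give
$$
\norm u_{L^2(K)}^2\le e^{C\kappa}M^{-1/2}\cN^2+e^{C\kappa}M^C\big(\norm f\cN+(m(h^{\delta_0})+h^{1/4})\cN^2\big).
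$$
Choose $M=e^{C_1\kappa}$, with $C_1$ so large that the first term is at most $\cN^2/8$.

Let $\delta\le\delta_0$ and $\vartheta=m(h^\delta)+h$, so that $\vartheta\to0$ as $h\to0$. In the region of the theorem, $e^\kappa\le e^2\vartheta^{-\delta}\le e^2h^{-\delta}$. Also $m(h^{\delta_0})+h^{1/4}\le2\vartheta^{1/4}$. For $\delta$ small and then $h$ small, the restriction on $M$ is therefore satisfied, and the last term is at most $\cN^2/8$. Hence $\cN^2\lesssim\norm f\cN$.
\end{proof}

\section{Flat surfaces and exterior polygonal domains}

Let $X$ be as in Theorem~\ref{thm:flat}. We first show that (H0) is necessary in (a). If it fails, $\{\chi=1\}$ contains geodesic segments of arbitrarily large length $T$, which after a perturbation lie on non-closed geodesics. Develop a thin rectangle around such a segment into the plane, and push $e^{i\lambda z_1}a(z_1/T)b(z_2)$ forward to $X$, where $a,b$ are cutoffs. Overlapping sheets have different directions and are asymptotically orthogonal. The resulting function $v$ therefore satisfies $\norm{(\Lap-\lambda^2)v}\le(C\lambda/T+O(1))\norm v$ as $\lambda\to\infty$. For large $T$ this contradicts \eqref{NT}.

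From now on we assume (H0).

\subsection{Reduction to the links}
The links are oriented circles with arclength coordinate $\theta$. A \emph{saddle connection} is an oriented geodesic from a cone point to a cone point with none in between. A flat surface has finitely many of bounded length, so by (H0) they form a finite set $\cS$. A saddle connection $e$ has a length $L_e$, a departure point $e^-\in\Gamma$ and an arrival point $e^+\in\Gamma$.

Define matrices $P_\pm$ by $(P_\pm)_{ee'}=1$ if $e^-=e'^+\pm\pi$, and $0$ otherwise. They are partial permutation matrices, and words in them describe the geometric geodesics between cone points. Each of $P_+$ and $P_-$ is nilpotent. Indeed, a cycle of one of them makes the angle $\pi$ always on the same side, so a parallel translate of it would be a closed geodesic in $X^\circ$.

We consider sequences of solutions with $h\to0$ and $\cN=O(1)$, in two regimes. In the first, $\Im\lambda$ is bounded and \emph{negligible} means $o(1)$ in $L^2$. In the second, $\kappa=O(\log(1/h))$ and negligible means $O(h^\infty)$. A function is negligible at a point of phase space if it becomes negligible after we apply an operator elliptic there. We use the standard propagation theorem: if the source is negligible along a geodesic segment in $X^\circ$, then the solution is negligible at one end exactly when it is negligible at the other. This follows from Duhamel's formula and Egorov's theorem, which show that propagation over a length $s$ costs a factor $Ce^{\kappa s}$.

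We may always arrange that $f=0$ for $r<3$. To see this, complete the collar of a cone point to a surface of revolution $dr^2+w(r)^2d\theta^2$ with $w'>0$ and a Euclidean end. It satisfies (H1), since $(w\dot r)\dot{\ }=w'$ along geodesics, and it has $m=0$. Apply Theorem~\ref{thm:main} at $\bar\lambda$, where $\Im\bar\lambda\ge-1$, and take complex conjugates. This gives a solution of $(\Lap-\lambda^2)u_1=h^{-1}f$ in the collar with $\norm{u_1}\le C\norm f$. Cut it off between $r=3$ and $r=4$ and subtract it from $u$. This changes $u$ and $f$ by $O(\norm f)$.

Near each cone point we now have $u=\sum_kc_kJ_{|k|}(\lambda r)e^{ik\theta}$ for $r<3$, with $k$ running over the frequencies of the link. Fix $\psi\in C_c^\infty((-\frac12,\frac12))$ equal to $1$ on $[-\frac14,\frac14]$, and define functions on $Y$ by
$$
a^\pm=h^{1/2}\sum_k\psi(hk)e^{\mp i\pi|k|/2}c_ke^{ik\theta}.
$$
Then
$$
a^+=Sa^-,\qquad S=e^{-i\pi|D_\theta|}.
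$$
The operator $S$ translates positive frequencies by $\pi$ and negative ones by $-\pi$. Its kernel is therefore smooth away from $\theta-\theta'=\pm\pi$. Use the local coordinates $e^\pm+t$, and let $\Pi_\pm$ be the projections onto positive and negative frequencies on $\RR$. The part of $S$ mapping small neighborhoods of the points $e'^+$ to small neighborhoods of the points $e^-$ is then
\begin{equation}\label{Slocal}
Q+\mathsf K,\qquad Q=\Pi_+P_++\Pi_-P_-,
\end{equation}
where $\mathsf K$ has a smooth kernel.

Schl\"afli's formula \cite[\S6.2]{Wa} reads $J_\nu(x)=\frac1{2\pi}\int e^{ix\sin t-i\nu t}dt$, along the contour from $-\pi-i\infty$ through $[-\pi,\pi]$ to $\pi-i\infty$. For $x=\lambda r$, $1\le r\le2$ and $0\le h\nu\le\frac12$, the phase is stationary only within $\pi/6$ of $\pm\pi/2$. Stationary phase gives $h\lesssim\int_1^2|J_\nu(\lambda r)|^2dr$, and hence $\norm{a^\pm}\lesssim\cN$. Let $\beta$ be an even cutoff equal to $1$ on $|t|\le\pi/4$ and supported in $|t|<\pi/3$. Discarding the non-stationary part, we find for $1\le r\le2$ that
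\begin{equation}\label{planewaves}
\psi(hD_\theta)u=\frac{h^{-1/2}}{2\pi}\sum_\pm\int\beta(t)e^{\pm i\lambda r\cos t}a^\pm(\theta+t)\,dt+O(h^\infty).
\end{equation}
In Euclidean coordinates each term is microlocally of the form
$$
Ea(z)=\frac{h^{-1/2}}{2\pi}\int e^{i\lambda(z_1\cos t+z_2\sin t)}a(t)\,dt .
$$
This function solves the Helmholtz equation, and $E$ is an elliptic Fourier integral operator. It associates to $(t,\eta)$ the line with direction $t$ and angular momentum $\eta$. The imaginary part of $\lambda$ contributes a weight $\lesssim1$, each derivative of which costs only a factor $\kappa$. So for $|\eta|<\frac14$, the function $a^+$ is negligible at $(\theta,\eta)$ exactly when $u$ is negligible on the corresponding outgoing ray. The same holds for $a^-$ and incoming rays.

\begin{lemma}\label{lem:transfer}
\textup{(i)} If $\theta\notin\Gamma$ and $f$ is negligible along the geodesic arriving at $\theta$, then $a^-$ is negligible at $(\theta,0)$.

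\textup{(ii)} If $f$ is negligible along $e\in\cS$, then
$$
a^-(e^++t)-e^{i\lambda L_e\cos t}a^+(e^-+t)
$$
is negligible at $(t,\eta)=(0,0)$.
\end{lemma}

\begin{proof}
In (i) the geodesic comes from $\cI$. For (ii), develop a neighborhood of $e$ into the plane, with endpoints $(0,0)$ and $(L_e,0)$. By \eqref{planewaves}, microlocally along $e$, the solution $u$ equals $E(a^+(e^-+t))$ near the start and $E(e^{-i\lambda L_e\cos t}a^-(e^++t))$ near the end. The first equality propagates along $e$, and $E$ is elliptic.
\end{proof}

\subsection{A Wiener--Hopf problem}
For $\omega\in\CC^\cS$ and $\Re z\ge0$, define an operator on $L^2(\RR_x;\CC^\cS)$ by
$$
\cM_\omega(z)=Q\,\diag\big(\omega_ee^{-zL_ex^2/2}\big).
$$
The operator $\cM_\omega(i)$ will describe propagation within distance $h^{1/2}$ of the saddle connections. Note that $\norm Q\le1$.

\begin{lemma}\label{lem:WH}
The operator $I-\cM_\omega(i)$ is Fredholm of index $0$. It is invertible if $|\omega_e|\le1$ for all $e$.
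\end{lemma}

\begin{proof}
Put
$$
A_\pm(x)=I-P_\pm\diag(\omega_ee^{-iL_ex^2/2}),\qquad G=A_+A_-^{-1}.
$$
The matrices $A_\pm$ are unipotent. Hence $\det G=1$, and $G$ and $G^{-1}$ are entire and bounded in the sectors $\Im x^2\le0$. We have
$$
(I-\cM_\omega(i))A_-^{-1}=\Pi_+G+\Pi_-.
$$
This operator is triangular with respect to $\Pi_\pm$. Its diagonal entries are the identity and the Toeplitz operator $\Pi_+G\Pi_+$. In the same way, $I-\cM_\omega(1)$ is equivalent to the Toeplitz operator with symbol $x\mapsto G(e^{-i\pi/4}x)$.

On the line $e^{-i\pi/4}\RR$, the function $G-I$ is Schwartz. The theorem of Gohberg and Krein \cite{GK} therefore gives a factorization on this line,
$$
G=G_-D_0G_+,\qquad D_0=\diag\Big(\Big(\frac{x-e^{i\pi/4}}{x+e^{i\pi/4}}\Big)^{k_j}\Big),\qquad\sum k_j=0 .
$$
Here $G_+$ and $G_+^{-1}$ are bounded and holomorphic above the line, $G_-$ and $G_-^{-1}$ are bounded and holomorphic below it, and all are continuous up to it.

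Continue $G_+$ to $3\pi/4\le\arg x\le\pi$ as $D_0^{-1}G_-^{-1}G$. Continue $G_-$ to $-\pi/4\le\arg x\le0$ as $GG_+^{-1}D_0^{-1}$. These continuations and their inverses are bounded. So the same factorization holds on the real line, with factors invertible in $H^\infty$ of the upper and lower half-planes. Both Toeplitz operators are thus Fredholm of index $0$, with kernels of dimension $\sum\max(-k_j,0)$.

If all $|\omega_e|\le1$, then $\norm{\cM_\omega(1)b}<\norm b$ for $b\ne0$, so this dimension is zero.
\end{proof}

\subsection{The estimate in a strip}

\begin{proposition}\label{prop:strip}
Suppose that $\Re\lambda_j\to\infty$, that $\Im\lambda_j\le1$ is bounded, and that $e^{i\lambda_jL_e}\to\omega_e$ for each $e$. If $I-\cM_\omega(i)$ is invertible, then $|\lambda_j|\,\norm{\chi R(\lambda_j)\chi}$ is bounded for large $j$.
\end{proposition}

\begin{proof}
Suppose not. Pass to a subsequence, and move the $\lambda_j$ slightly off any poles. We get solutions with $\norm u_{L^2(K)}\to1$ and $f\to0$, and with $f=0$ for $r<3$. We are in the first regime.

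Since $\Gamma$ is finite, Lemma~\ref{lem:transfer}(i) shows that $a^-\to0$ weakly. Operators with smooth kernels thus send $a^-$ to $o(1)$. The operator $S$ commutes with $\Psi_\delta=\psi(hD_\theta/\delta)$, and its kernel is singular only at $\theta-\theta'=\pm\pi$. It follows that $a^+$ is negligible at $(\theta,0)$ unless $\theta\in\Gamma\pm\pi$.

Every backward geodesic reaches $\cI$ or a cone point. So $u$ is negligible off the finitely many geodesics $\gamma_\theta$ with $\theta\in\Gamma\pm\pi$. Each of their finitely many passages through the collar is either radial or has $|\eta|>\delta$, if $\delta$ is small. Hence $\Psi_\delta a^-$ is negligible off $\Gamma\times\{0\}$, and $\Psi_\delta a^+$ is negligible off $(\Gamma\pm\pi)\times\{0\}$.

Let $b_e(t)$ and $b'_e(t)$ be the functions $\Psi_\delta a^+(e^-+t)$ and $\Psi_\delta a^-(e^++t)$, cut off to a small neighborhood of $t=0$. They concentrate at $(0,0)$ and tend weakly to $0$. Lemma~\ref{lem:transfer}(ii) and \eqref{Slocal} give, in $L^2(\RR;\CC^\cS)$,
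$$
b'=\diag(e^{i\lambda L_e\cos t})\,b+o(1),\qquad b=Qb'+o(1).
$$

Apply the unitary operator induced by a compactly supported diffeomorphism $t\mapsto s$ with $s=2\sin(t/2)$ near $0$. Conjugation by it changes $\Pi_\pm$ by a compact operator, which produces only another $o(1)$. Now $\cos t=1-s^2/2$, and $e^{\Im\lambda\,L_es^2/2}$ may be replaced by $1$ because $b$ concentrates at $0$. The unitary rescaling $s=h^{1/2}x$ commutes with $\Pi_\pm$. It turns our equations into $(I-\cM_\omega(i))b=o(1)$.

Therefore $b\to0$ and $b'\to0$, and so $\Psi_\delta a^\pm\to0$. Then $u$ is negligible at every point of $\Sigma^\circ$. Ellipticity off $\Sigma$ and Lemma~\ref{lem:morawetz} give $\norm u_{L^2(K)}\to0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}\textup{(a)}]
Suppose that the estimate fails in every half-plane $\Im\lambda>-\delta$. Then it fails along a sequence on which $\Im\lambda_j$ converges to a point of $[0,1]$ and each $e^{i\lambda_jL_e}$ converges. The limits satisfy $|\omega_e|\le1$. This contradicts Lemma~\ref{lem:WH} and Proposition~\ref{prop:strip}.
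\end{proof}

\subsection{The logarithmic region}

\begin{proof}[Proof of Theorem~\ref{thm:flat}\textup{(b)}]
As there are no cycles, a geometric geodesic contains each saddle connection at most once. So $D<\infty$ and (H1) holds.

An interval of directions disjoint from $\Gamma$ sweeps out an immersed infinite sector in $X^\circ$. Hence $Y_\ep$ lies within $C\ep$ of $\Gamma$, and $m(\ep)=O(\ep)$. Corollary~\ref{cor:main} now gives \eqref{NT} for $\Im\lambda>-\delta'\log\Re\lambda$, for some $\delta'>0$. Below this curve any polynomial bound implies \eqref{NT}, once $T$ is increased. If there is no polynomial bound, we obtain a sequence in the second regime with
$$
\norm u_{L^2(K)}\to1,\qquad f=O(h^\infty),\qquad\Im\lambda\le-1,\qquad e^{\kappa D}\le Ch^{-1/2+\delta D}.
$$

For a cutoff $\chi_j$ equal to $1$ near $0$ and with small support, define $\cT_j$ on $L^2(Y)$ by
$$
(\cT_ja)(e^++t)=\chi_j(t)e^{i\lambda L_e\cos t}a(e^-+t),
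$$
and by zero elsewhere. By Lemma~\ref{lem:transfer}, $a^--\cT_jSa^-$ is negligible on the zero section, and hence near it. The operator $\cT_j$ shifts $\eta$ by $L_e\sin t$. So, given $\delta_{j-1}$, we can choose $\chi_j$ and then $\delta_j$ such that, modulo $O(h^\infty)$,
$$
\Psi_{\delta_j}a^-=\Psi_{\delta_j}\cT_jSa^-,\qquad\Psi_{\delta_j}\cT_j=\Psi_{\delta_j}\cT_j\Psi_{\delta_{j-1}} .
$$
By induction, for every $N$,
\begin{equation}\label{iterate}
\Psi_{\delta_N}a^-=\Psi_{\delta_N}\cT_NS\cdots\cT_1Sa^-+O(h^\infty).
\end{equation}

Expand the $N-1$ inner factors $S$ by \eqref{Slocal}. Each resulting term is a product of \emph{runs}, separated by entries of $\mathsf K$. A run $\mathsf R$ is an alternating product of multipliers $\chi_j(t)e^{i\lambda L_e\cos t}$ and projections $\Pi_\pm$. It follows a geometric geodesic of some length $L\le D$, so $\norm{\mathsf R}\le e^{\kappa D}$. We claim that for small $\ep>0$ and large $A$,
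\begin{equation}\label{run}
|\langle\mathsf R\phi,\phi'\rangle|\le Ch^{1/2-\ep}e^{\kappa D}\norm\phi_{H^A}\norm{\phi'}_{H^A}.
\end{equation}

Let $\vartheta=\psi(t/h^{1/2-\ep})$. On the support of $1-\vartheta$, each integration by parts against $e^{i\lambda L'\cos t}$, $L'>0$, gains a factor $h/t^2\le Ch^{2\ep}$. Such an exponential oscillates with negative frequency for $t>0$ and with positive frequency for $t<0$. So when $\mathsf R$ is applied to $(1-\vartheta)\phi$, each $\Pi_\pm$ acts as multiplication by $1_{\mp t>0}$, up to a power of $h$ that is as large as we please if $A$ is large. The outcome is $e^{i\lambda L\cos t}$ times an amplitude of the same type as $(1-\vartheta)\phi$. Its pairing with $\phi'$ or $\vartheta\phi'$ is equally small, by non-stationary phase. The same argument applies to $\mathsf R^*(1-\vartheta)\phi'$. There remains $\langle\mathsf R\vartheta\phi,\vartheta\phi'\rangle$. Since $\norm{\vartheta\phi}\le Ch^{1/4-\ep/2}\sup|\phi|$, this proves \eqref{run}.

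Take $\ep=\delta D/2$. Each run lying between two factors $\mathsf K$ contributes $O(h^{\delta D/2})$, and there are at least $N\min_eL_e/D-2$ such runs. So \eqref{iterate} gives $\Psi_{\delta_N}a^\pm=O(h^{cN-C})$, with $c>0$ and $C$ independent of $N$.

Passing from $a^+$ to $u$, and then propagating for a bounded length, costs a power of $h$ that is also independent of $N$. Hence $u=O(h^{cN-C})$ microlocally at each point of $\Sigma$ over $K\cap\{r\ge1\}$, and so in $L^2$ of that set. For the rest, cut $u$ off between $r=1$ and $r=2$, and use $\norm v\le|\Im\lambda^2|^{-1}\norm{(\Lap-\lambda^2)v}$. For $N$ large we get $\norm u_{L^2(K)}\to0$, a contradiction.
\end{proof}

\subsection{Resonances near a horizontal line}

\begin{proof}[Proof of Theorem~\ref{thm:flat}\textup{(c)}]
For $\zeta\in\CC$ let $\mathcal A(\zeta)=I-\cM_\omega(i)$ with $\omega_e=e^{i\zeta L_e}$. By Lemma~\ref{lem:WH} and the analytic Fredholm theorem, $\mathcal A(\zeta)^{-1}$ is meromorphic, with no poles in $\Im\zeta\ge0$. We first find a pole.

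Let $e$ lie on a closed geometric geodesic, let $\mathbf e\in\CC^\cS$ be the corresponding basis vector, and let $\phi_z(x)=(1+zx^2)^{-1}$. For $\Im\zeta>0$ the Neumann series gives
\begin{equation}\label{dirichlet}
\int\phi_i\,\mathbf e\cdot\mathcal A(\zeta)^{-1}(\phi_i\mathbf e)\,dx=\sum_\gamma c_\gamma(i)e^{i\zeta L_\gamma}.
\end{equation}
The sum is over the words $\gamma$ in $P_\pm$ leading from $e$ to $e$, and $L_\gamma$ is the length travelled. The coefficients are
$$
c_\gamma(z)=\int\phi_z\,\Pi_\pm e^{-zL_{e_k}x^2/2}\cdots\Pi_\pm e^{-zL_{e_1}x^2/2}\phi_z\,dx .
$$
The function $z^{1/2}c_\gamma(z)$ is holomorphic for $\Re z>0$ and continuous up to $z=i$. By scaling it is constant for $z>0$. Hence $c_\gamma(i)=e^{-i\pi/4}c_\gamma(1)$.

On the Fourier side, $c_\gamma(1)$ is an integral over half-lines of a product of Gaussians and of the positive function $\hat\phi_1$. Restricting each variable to $\pm[1,2]$ gives $c_\gamma(1)\ge c^{k+1}$ with $c>0$. So \eqref{dirichlet} is a constant multiple of a Dirichlet series with positive coefficients. The iterates of the closed geodesic make it diverge when $-\Im\zeta$ is large. By Landau's theorem \cite[Chapter II, Theorem 5b]{Wi}, such a series is singular at the real point of its line of convergence. Thus \eqref{dirichlet} has a pole at some $\zeta_0=-i\Lambda$, with $\Lambda>0$.

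By simultaneous approximation, choose real $\tau_j\to\infty$ with $e^{i\tau_jL_e}\to1$ for all $e$. Let $\mathbb D$ be a small closed disc about $\zeta_0$ containing no other pole. It suffices to show that $\tau_j+\mathbb D$ contains a resonance for all large $j$. Suppose that this fails along a subsequence. By Proposition~\ref{prop:strip}, $|\lambda|\,\norm{\chi R(\lambda)\chi}$ is uniformly bounded on $\tau_j+\pa\mathbb D$. By the maximum principle it is uniformly bounded on $\tau_j+\mathbb D$.

Fix $\zeta\in\mathbb D\setminus\{\zeta_0\}$ and $g\in C_c^\infty(\RR;\CC^\cS)$. Let $\lambda=\tau_j+\zeta$ and $g^h(t)=h^{-1/4}g(h^{-1/2}t)$. Let $\psi_1(r)$ increase from $0$ to $1$ between $r=3$ and $r=4$. Define $f$ as the sum over $e$ of the functions $h[\Lap,\psi_1]Eg^h_e$, each cut off to a narrow sector about the initial part of $e$. Then $\limsup\norm f\le C\norm g$, and $f$ is negligible off the saddle connections. In the developed neighborhood of $e$, the function $u-\psi_1Eg_e^h$ solves the homogeneous equation microlocally along $e$. So Lemma~\ref{lem:transfer}(ii) holds with $a^+(e^-+t)$ replaced by $a^+(e^-+t)+g_e^h(t)$.

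Let $b$ and $b'$ be weak limits of $h^{1/4}a^+(e^-+h^{1/2}x)$ and $h^{1/4}a^-(e^++h^{1/2}x)$. Test functions of $x$ are microlocalized at $(t,\eta)=(0,0)$. Therefore Lemma~\ref{lem:transfer} and \eqref{Slocal} give
$$
b'=\diag\big(e^{i\zeta L_e}e^{-iL_ex^2/2}\big)(b+g),\qquad b=Qb' .
$$
That is, $b+g=\mathcal A(\zeta)^{-1}g$. The resolvent bound gives $\norm b\le C\norm g$, with $C$ independent of $\zeta$ and $g$. Thus $\mathcal A(\zeta)^{-1}$ is bounded near its pole, a contradiction.
\end{proof}

\subsection{Polygons}\label{sec:polygons}

\begin{proof}[Proof of Corollary~\ref{cor:polygon}]
The double $X$ of $\RR^2\setminus\Omega$ is an orientable flat surface with two ends and a reflection $\iota$. The Neumann and Dirichlet Laplacians are the even and odd parts of its Friedrichs Laplacian \cite{BFHM}. Any geodesic segment in $X^\circ$ can be approximated by geodesics that never meet a cone point, so (H0) is the billiard condition in the statement. The upper bounds are thus inherited from $X$.

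For necessity, choose the long segment at the start of this section on a non-periodic billiard trajectory, and take the even or odd part of $v$.

For (c), the source $f$ is even if $g_{\iota e}(x)=g_e(-x)$. Replace $\phi_i\mathbf e$ by $\phi_i(\mathbf e+\iota\mathbf e)$ in \eqref{dirichlet}. This only adds positive terms to the series, and the argument goes through for the even part of the resolvent.
\end{proof}

With $\mathbf e-\iota\mathbf e$ instead, the same argument proves (c) for the Dirichlet problem, provided that no geometric geodesic leads from $\iota e$ to $e$. For example, let
$$
\Omega=\big([-1,0]\times[0,1]\big)\cup\big([1,2]\times[-1,0]\big).
$$
A billiard trajectory missing the vertices reflects at most twice. The segment $e$ from $(0,0)$ to $(1,0)$, followed by its reverse on the other sheet, is a closed geometric geodesic. All other continuations escape along the horizontal axis. So both boundary problems satisfy \eqref{NT} on the real axis, and neither has a logarithmic resonance-free region.

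\section{Trapping by diffraction}

We now prove Theorem~\ref{thm:example}. The idea is that a cone point of angle $4\pi$ can send a wave straight back, even though the wave occupies little more than half of the directions on each sheet. We place two such mirrors face to face, arranged so that no ray is returned by both.

\subsection{The angular profile}

\begin{lemma}\label{lem:profile}
For $0<\ep\le1$ there is a smooth function
$$
a_\ep(\theta)=\Re\sum_{j\ge0}c_je^{i(2j+1/2)\theta},
$$
with $c_j$ rapidly decreasing and $\int_0^{2\pi}a_\ep^2=1$, that has the following properties.
\begin{enumerate}
\item[(i)] It is positive on $(0,\pi+\ep)$ and zero on $[\pi+\ep,2\pi]$.
\item[(ii)] At a small distance $t$ inside either end of $(0,\pi+\ep)$, it equals $e^{-\ep/t}$ times a smooth positive function.
\item[(iii)] The integral of $a_\ep^2$ over $I_\ep=[0,\ep]\cup[\pi,\pi+\ep]$ tends to $0$ as $\ep\to0$.
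\end{enumerate}
\end{lemma}

\begin{proof}
Let $\vartheta$ be smooth, equal to $0$ for $t\le0$ and to $\pi/2$ for $t\ge1$, and strictly increasing in between. We require $\sin\vartheta(t)=\cos\vartheta(1-t)=e^{-1/t}$ for small $t>0$. For $\Im\theta>0$ put
$$
\Phi(\theta)=\exp\Big(-\frac1\pi\int\log\sin(\theta-\ep t)\,\vartheta'(t)\,dt\Big),
$$
using the branch $\log\sin\theta=\log(i/2)-i\theta+\log(1-e^{2i\theta})$. Then $\Phi$ is $e^{i\theta/2}$ times a holomorphic function of $e^{2i\theta}$, and is smooth and nonzero up to the real axis.

We have $\Phi(\theta+\pi)=i\Phi(\theta)$, and $\arg\Phi(\theta)=\vartheta(\theta/\ep)-\pi/2$ on $[0,\pi]$. So for $0\le\theta\le\pi$,
$$
\Re\Phi(\theta)=|\Phi(\theta)|\sin\vartheta(\theta/\ep),\qquad\Re\Phi(\theta+\pi)=|\Phi(\theta)|\cos\vartheta(\theta/\ep).
$$
Let $a_\ep$ be $\Re\Phi$, normalized. This gives (i) and (ii).

For $|\theta|\le\pi/2$, $|\Phi|$ is comparable to $(|\theta|+\ep)^{-1/2}$, uniformly in $\ep$. So $(\Re\Phi)^2$ has integral $O(1)$ over $I_\ep$, and at least $c\log(1/\ep)$ over $[0,2\pi]$. This gives (iii).
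\end{proof}

Define $F\colon[0,\pi+1]\to[0,\pi+\ep]$ by $\int_0^\theta a_1^2=\int_0^{F(\theta)}a_\ep^2$. Then
\begin{equation}\label{match}
a_1=(F')^{1/2}\,a_\ep\circ F .
\end{equation}
The map $F$ is a diffeomorphism up to the endpoints. Indeed, (ii) gives $\int_0^ta_\ep^2=t^2e^{-2\ep/t}v_\ep(t)$, with $v_\ep$ smooth and positive. Substituting $F=\ep t/(1+tx)$ turns the defining equation into
$$
\ep^2(1+tx)^{-2}e^{-2x}v_\ep(F)=v_1(t),
$$
which has a smooth solution $x(t)$ by the implicit function theorem. The other endpoint is treated in the same way.

By (iii), $F^{-1}(I_\ep)$ shrinks to $\{0,\pi+1\}$ as $\ep\to0$. Fix $\ep$ so small that
\begin{equation}\label{noopposite}
\text{no two points of }F^{-1}(I_\ep)\text{ differ by }\pi .
\end{equation}

\subsection{The surface}
Extend $F$ to a diffeomorphism of $\RR/2\pi\mathbb Z$. Give the sphere a metric
$$
ds^2+w(s,\theta)^2d\theta^2,\qquad0<s<1,
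$$
with $w=s$ near $s=0$ and $w=(1-s)F'(\theta)$ near $s=1$. This metric is smooth, and flat near the poles $p$ and $q$, where the polar angles are $\theta$ and $F(\theta)$. The meridians are geodesics. Let $\cB$ be the closed lune $0\le\theta\le\pi+1$.

No geodesic ray stays in $\cB$. Suppose first that such a ray consists of meridians. It passes successively through $q$, $p$ and $q$. The two meridians meeting at $p$ each have an opposite meridian at $q$ inside $\cB$, so both lie in $F^{-1}(I_\ep)$. They are opposite at $p$, which contradicts \eqref{noopposite}. Along any other geodesic $\theta$ is monotone, and so converges. A limit geodesic would then remain in a single meridian for all time, which is impossible.

Let $\cB_\varrho$ be the closed $\varrho$-neighborhood of $\cB$, with $\varrho$ small. In Fermi coordinates on the outer side of each bounding meridian, the metric is $dt^2+(1+j(s,t))ds^2$. Here $j=O(t^2)$, and $j=0$ near the poles. Multiply $j$ by a cutoff in $t/\varrho$ that equals $1$ for $t\le\varrho/4$ and $0$ for $t\ge\varrho/2$. This leaves $\cB$ unchanged and perturbs the metric by $O(\varrho)$ in $C^1$. By compactness, for $\varrho$ small the geodesic segments in $\cB_\varrho$ have bounded length. Moreover, $\cB_\varrho$ is now a disc, flat near its boundary, and bounded by two straight sides of equal length.

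Take the double cover of $\cB_\varrho$ branched at $p$, at $q$, and at one interior point of the flat region outside $\cB$. As the number of branch points is odd, its boundary is connected and has four equal sides. Glue it to the exterior of a square in $\RR^2$. The result is a conic surface $X$ with one Euclidean end.

The surface $X$ satisfies (H1). A geometric geodesic that leaves the cover enters the exterior of a convex set and never returns. While it stays in the cover, it projects to an ordinary geodesic of $\cB_\varrho$. This is clear at the branch points. At a corner it holds because an arc of length $\pi$ in the link cannot cross the exterior sector, whose angle is $3\pi/2$. So the geodesic spends a bounded time in the cover.

\subsection{The quasimode}
On the two lifts of $\cB$, regard $\theta$ as an element of $\RR/4\pi\mathbb Z$. For $\lambda\in\pi\mathbb N$ put
$$
u_0=w^{-1/2}a_1(\theta)\sin\lambda s
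$$
there, and extend by zero. This function is smooth away from $p$ and $q$. Since $w^{-1/2}$ solves the transport equation,
$$
(\Lap-\lambda^2)u_0=\sin(\lambda s)\,\Lap(w^{-1/2}a_1),
$$
which is $O(1)$ away from the poles. Near $p$ we have $u_0=r^{-1/2}a_1(\theta)\sin\lambda r$. Near $q$, by \eqref{match}, $u_0=\pm r^{-1/2}a_\ep(\theta')\sin\lambda r$ in the polar angle $\theta'=F(\theta)$.

Let $B_j(x)=(-1)^j(\pi x/2)^{1/2}J_{2j+1/2}(x)$. For $x\ge1$,
$$
|B_j(x)-\sin x|+|B_j'(x)-\cos x|\le C(1+j)^3/x .
$$
For $x\ge(1+j)^2$ this follows from the large-$x$ asymptotics of $J_\nu$, Bessel's equation and Gronwall's inequality. For smaller $x$ it follows from the uniform boundedness of $J_\nu$ and $J_\nu'$.

With the coefficients $c_j$ of $a_1$, the function
$$
u_p=r^{-1/2}\sum_jB_j(\lambda r)\Re\big(c_je^{i(2j+1/2)\theta}\big)
$$
is an exact finite-energy solution of the Helmholtz equation near $p$. On a fixed small annulus, $u_p-u_0=O(\lambda^{-1})$ and $\pa_r(u_p-u_0)=O(1)$. Define $u_q$ in the same way from $\pm a_\ep$.

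Patch $u_p$ and $u_q$ to $u_0$ with fixed radial cutoffs. We obtain a function $u$ in the domain of $\Lap$, supported in $\{\chi=1\}$, with
$$
\norm u\ge c,\qquad\norm{(\Lap-\lambda^2)u}\le C .
$$
Since $u=R(\lambda)(\Lap-\lambda^2)u$, it follows that $\norm{\chi R(\lambda)\chi}\ge c/C$ for all large $\lambda\in\pi\mathbb N$. This proves Theorem~\ref{thm:example}.\qed

\end{document}
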